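\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
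\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\sss}{\mathrm{ss}}

\begin{document}

\title[Semisimplicity for centre-free monodromy]{Semisimplicity of \'etale cohomology of Shimura varieties for centre-free monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee proved that the $\pi$-part of the cohomology of certain Shimura varieties is a semisimple Galois representation, provided that the minuscule Galois representations attached to $\pi$ are strongly irreducible and have distinct Hodge--Tate weights. We show, for every Shimura datum of abelian type, that it suffices for the connected monodromy group of the adjoint Galois representation to have trivial centre. The minuscule representations may then be reducible and have repeated weights. In particular, the cuspidal cohomology of a Hilbert--Siegel variety which is Steinberg at one place is semisimple, in every weight and for every $\ell$. The proof rests on an Eichler--Shimura relation for the minimal polynomial of a strongly regular Satake parameter.
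\end{abstract}

\maketitle

\section{Introduction}

Let $(G,X)$ be a Shimura datum of abelian type, with reflex field $E$ and Hodge cocharacter $\mu$, and let $\Sh_K$ be the associated Shimura varieties, of dimension $d$. Fix a prime $\ell$ and an isomorphism $\Ql\simeq\bbC$. Let $\xi$ be an irreducible algebraic representation of $G$ over $\Ql$ which kills $Z_G(\bbQ)\cap K$ for small $K$, and let $\calL_\xi$ be the local system it defines. By Zucker's conjecture \cite{Loo,SS} and \cite{BC}, the intersection cohomology of the minimal compactification is computed by the $\xi$-cohomological representations $\pi=\pi_\infty\otimes\pi^\infty$ in the discrete spectrum of $G$. In particular
\[
\varinjlim_K IH^i(\Sh^{\min}_{K,\bar E},\calL_\xi)=\bigoplus_{\pi^\infty}V^i(\pi^\infty)\otimes\pi^\infty ,
\]
and the absolute Galois group $\Gamma_E$ acts on each multiplicity space through a representation
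\[
\sigma_{\pi^\infty}:\Gamma_E\longrightarrow\GL(V^i(\pi^\infty)).
\]
The conjecture of Grothendieck and Serre predicts that $\sigma_{\pi^\infty}$ is semisimple. Counting points only gives access to its semisimplification.

Let $r_{-\mu}:\hG\to\GL(V_{-\mu})$ be the irreducible representation with extreme weight $-\mu$. We write $\hG_\mu$ for the image of $\hG$ in $\PGL(V_{-\mu})$ and $\hg_\mu$ for its Lie algebra. Thus $\hG_\mu$ is the product of those simple factors of the adjoint group of $\hG$ which correspond to the non-compact factors of $G^{\ad}_\bbR$. Let $E'/E$ be a finite extension which splits $G$. If $v$ is a place of $E'$ with $E'_v=\bbQ_p$ and $\pi_p$ is unramified, then $\pi_p$ has a Satake parameter $s_v\in\hG(\Ql)$. Such places have density one. Finally, for any $\ell$-adic representation $\rho$ we denote by $M_\rho$ its \emph{connected monodromy group}, the identity component of the Zariski closure of its image.

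The Langlands correspondence, as formulated in \cite{BG}, attaches to $\pi$ a semisimple Galois representation $\phi_\pi$. Its Frobenius classes are given by the $s_v$, and its Hodge--Tate cocharacters by the infinitesimal character of $\pi_\infty$. We need only its composite with the adjoint action on $\hg_\mu$, and only the following two properties of that composite.

\begin{definition}\label{def:adjoint}
An \emph{adjoint Galois representation} for $\pi^\infty$ is a continuous, semisimple, almost everywhere unramified representation $\theta$ of $\Gamma_{E'}$ over $\Ql$, for some $E'$ as above, such that:
\begin{enumerate}
\item[(a)] for $v$ in a set of density one, $\theta(\Frob_v)$ has the same characteristic polynomial as $\Ad(s_v)$ acting on $\hg_\mu$;
\item[(b)] the characteristic polynomial of some element of $M_\theta$ vanishes at $1$ to order at most the rank of $\hg_\mu$.
\end{enumerate}
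\end{definition}

Condition (b) puts no restriction on $\xi$. The infinitesimal character of a cohomological representation is always regular, so (b) follows from the prescribed Hodge--Tate cocharacter of $\phi_\pi$ (Lemma \ref{lem:sen}). Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(G,X)$ be any Shimura datum of abelian type. Suppose that $\pi^\infty$ has an adjoint Galois representation $\theta$ such that $M_\theta$ has trivial centre. Then $\sigma_{\pi^\infty}$ is semisimple, in every degree $i$.
\end{theorem}

The closest earlier result is due to Lee \cite[Theorem 1.0.1]{Lee}, who extended work of Nekov\'a\v{r} \cite{Nek} on quaternionic Shimura varieties and of Fayad--Nekov\'a\v{r} \cite{FN} on unitary ones. (For Hilbert modular varieties and non-CM forms there is now a second proof, by Jiang--Pan \cite{JP}.) Lee takes $G=\Res_{F/\bbQ}H$ with $F$ totally real, so that $r_{-\mu}\circ\phi_\pi$ is a tensor product of representations $\rho_{\pi,\mu_\tau}$ indexed by the real places $\tau$ of $F$. Her hypotheses are that each $\rho_{\pi,\mu_\tau}$
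\begin{enumerate}
\item[(L1)] is strongly irreducible, that is, irreducible on every open subgroup, and
\item[(L2)] has distinct Hodge--Tate weights.
\end{enumerate}
Hypothesis (L2) does restrict $\xi$. With constant coefficients it fails for $\GSp_{2g}$ as soon as $g\geq3$, because the weights are the subset sums of $\{1,\dots,g\}$. It also fails for unitary groups of signature $(a,b)$ with $a,b\geq 2$. Theorem \ref{thm:main} contains Lee's theorem, removes (L2), and allows one to replace (L1) by the absence of endoscopy over finite extensions.

\begin{corollary}\label{cor:lee}
Let $\phi_\pi:\Gamma_{E'}\to\hG(\Ql)$ be semisimple and almost everywhere unramified, match the $s_v$ modulo the centre, and have a Hodge--Tate cocharacter which is regular in $\hG$. Then $\sigma_{\pi^\infty}$ is semisimple in each of the following cases:
\begin{enumerate}
\item $G=\Res_{F/\bbQ}H$ and \textup{(L1)} holds;
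\item for every open subgroup $\Gamma\subset\Gamma_{E'}$, the centralizer of $\phi_\pi(\Gamma)$ in $\hG$ is the centre of $\hG$.
\end{enumerate}
In case \textup{(1)}, the assumption on the cocharacter can be replaced by \textup{(L2)}.
\end{corollary}

The hypothesis of Theorem \ref{thm:main} can be forced by a condition at one finite place. Let $F$ be totally real. Let $G^*$ be either $\GSp_{2g}$ with $g\geq2$, or the quasi-split form of $\GSO_{2n}$, $n\geq3$, considered in \cite{KS2}. Let $H$ be an inner form of $G^*$, and let $G=\Res_{F/\bbQ}H$.

\begin{theorem}\label{thm:steinberg}
Let $\pi^*$ be a cohomological cuspidal representation of $G^*(\bbA_F)$ which is a twist of the Steinberg representation at some finite place. In the orthogonal case, assume that its infinitesimal character remains regular in the standard representation. If $\pi^\infty$ agrees at almost all places with a twist of $\pi^*$, then $\sigma_{\pi^\infty}$ is semisimple for every $\ell$.
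\end{theorem}

These are the hypotheses under which Kret and Shin \cite{KS1,KS2} construct $\phi_\pi$. In \cite[Theorem 1.0.3]{Lee} it is assumed in addition that $\phi_\pi$ has Zariski dense image and, in the symplectic case, that the weight is regular in the spin representation.

The method also gives information when nothing is known about the size of the image. Call $\pi^\infty$ \emph{non-residual} if it is not the finite part of a $\xi$-cohomological representation in the residual spectrum. This is automatic if $\Sh_K$ is projective. By \cite{VZ,Wal}, it is also automatic if the highest weight of $\xi$ is regular.

\begin{theorem}\label{thm:general}
Suppose that $\pi^\infty$ is non-residual and has an adjoint Galois representation.
\begin{enumerate}
\item There is a finite extension $E''/E$ such that $\sigma_{\pi^\infty}(\Frob_v)$ is semisimple for $v$ in a set of places of $E''$ of density one.
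\item Let $\rho$ be a subquotient of the restriction of $\sigma_{\pi^\infty}$ to an open subgroup. If the centre of $M_{\rho^{\sss}}$ consists of scalars, then $\rho$ is semisimple. In particular, $\rho$ is never a non-split self-extension of a strongly irreducible representation.
\end{enumerate}
\end{theorem}

For cuspidal representations of unitary, symplectic and odd orthogonal groups, adjoint Galois representations exist in all cohomological weights. We draw the consequences in Theorem \ref{thm:classical}.

All of these results come from a refinement of the Eichler--Shimura relation, in which no automorphic Galois representation appears. We say that $s\in\hG(\Ql)$ is \emph{strongly regular} if the centralizer of its image in $\hG_\mu$ is a maximal torus of $\hG_\mu$.

\begin{theorem}\label{thm:ES}
Let $v$ be a place of $E'$ with $E'_v=\bbQ_p$, where $p\neq\ell$. Let $\pi_p$ be an irreducible unramified representation of $G(\bbQ_p)$ whose Satake parameter $s$ is strongly regular. Then every lift of $\Frob_v$ acts semisimply on the sum of all the copies of $\pi_p$ in $\varinjlim_K H^i(\Sh_{K,\bar E},\calL_\xi)$. The ratio of any two of its eigenvalues is a ratio of two eigenvalues of $r_{-\mu}(s)$.
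\end{theorem}

In \cite{Nek,FN,Lee}, Frobenius is factored into partial Frobenii, each killed by a \emph{characteristic} polynomial, and (L2) ensures that these polynomials usually have simple roots. We show instead that Frobenius is killed by a \emph{minimal} polynomial. For this we let the whole algebra of conjugation-equivariant maps $\hG\to\End(V_{-\mu})$ act on cohomology. At a strongly regular point, the fibre of $\hG\to\hG/\!/\hG$ is a single reduced conjugacy class, whether or not $r_{-\mu}(s)$ has repeated eigenvalues.

This algebra, and its action on the cohomology of Shimura varieties of Hodge type, are due to Xiao--Zhu \cite{XZ1,XZ2}. Wu \cite{Wu} compared that action with the Hecke action and deduced the usual congruence relation. We obtain the action from the Igusa stacks of Daniels--van Hoften--Kim--Zhang \cite{DHKZ} and the Hecke functors of Fargues--Scholze \cite{FS}, by the formalism of V.~Lafforgue \cite{Laf} and Lafforgue--Zhu \cite{LZ}. The passage from semisimple Frobenius elements to a semisimple representation follows the idea of \cite{Nek,FN}, with their irreducibility hypothesis replaced by a condition on the centre.

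We do not prove the full semisimplicity conjecture. When $M_\theta$ has non-trivial centre, as it does for endoscopic or CM forms, Theorem \ref{thm:general} leaves open the possibility of extensions between constituents with different central characters. Remark \ref{rem:sharp} explains why the conjugacy classes of generic Frobenius elements cannot rule these out.

\section{Eichler--Shimura relations for the minimal polynomial}

This section is devoted to Theorem \ref{thm:ES}. We fix $v$ and $p$ as there, so that $G_{\bbQ_p}$ is split and the local reflex field is $\bbQ_p$. Let $W$ be the Weil group of $\bbQ_p$, and let $\gamma\in W$ lift Frobenius. The theorem is unchanged if $r_{-\mu}$ is replaced by its dual, $s$ by $s^{-1}$, or $\gamma$ by $\gamma^{-1}$. The usual choices of sign therefore play no role.

Let $\calO$ be the ring of integers of a finite extension of $\bbQ_\ell$ which contains $\sqrt p$ and over which $\xi$ is defined. Fix a sufficiently small $K^p\subset G(\bbA_f^p)$ and a $K^p$-stable $\calO$-lattice $N$ in $\xi$. It defines an $\calO$-local system $\calL$ on the varieties $\Sh_{K^pK_p}$. For $n\geq1$ put $\Lambda=\calO/\ell^n$ and $\calL_n=\calL/\ell^n$.

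\subsection{Igusa stacks and Hecke functors}
Let $\calD$ be the derived category of \'etale sheaves of $\Lambda$-modules on $\Bun_{G,\bar\bbF_p}$. Let $i_1:[*/G(\bbQ_p)]\to\Bun_{G,\bar\bbF_p}$ be the open immersion of the trivial stratum. Sheaves on this stratum are smooth representations of $G(\bbQ_p)$. For a finite set $I$, let $\mathrm{Rep}(\hG^I)$ be the category of algebraic representations of $\hG^I$ on finite free $\calO$-modules. Fargues and Scholze \cite[\S IX.2]{FS} attach to $U\in\mathrm{Rep}(\hG^I)$ an endofunctor $T_U$ of $\calD$ with an action of $W^I$. The assignment $U\mapsto T_U$ is $\calO$-linear, monoidal and functorial in $I$. This requires no condition on $\ell$ other than $\ell\neq p$.

Let $\Gr_{\mu^{-1}}$ be the target of the Hodge--Tate period map, with its Beauville--Laszlo map to $\Bun_G$. Let $r:\hG\to\GL(V)$ be the minuscule representation over $\calO$ whose Hecke functor is defined by this Schubert variety. It is an $\calO$-form of $r_{-\mu}$ or of its dual. Our geometric input is the following.

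\begin{theorem}[{\cite[Theorem I and \S5]{DHKZ}}]\label{thm:igusa}
There is a $G(\bbA_f^p)$-equivariant tower of v-stacks $\bar\pi:\Igs_{K^p}\to\Bun_G$, and there are isomorphisms
\[
\Sh_{K^p}^{\diamondsuit}\simeq\Igs_{K^p}\times_{\Bun_G}\Gr_{\mu^{-1}}
\]
compatible with the tower, with the action of $G(\bbQ_p)$, and with the Frobenius $\varphi$. The last two act through the second factor. The projection to $\Igs_{K^p}$ is a v-cover.
\end{theorem}

The next proposition is proved in \cite[\S5]{DHKZ} for constant coefficients. We give the argument in order to include $\calL_n$.

\begin{proposition}\label{prop:sheaf}
There are an object $\calF\in\calD$ and $G(\bbQ_p)\times W$-equivariant isomorphisms
\[
\varinjlim_{K_p}H^i(\Sh_{K^pK_p,\bar E},\calL_n)(d/2)\simeq H^{i-d}(i_1^*T_V\calF).
\]
\end{proposition}

\begin{proof}
Choose an open normal subgroup $K_1^p\subset K^p$ which acts trivially on $N/\ell^n$. The map $u:\Igs_{K_1^p}\to\Igs_{K^p}$ is finite \'etale, because it becomes so on a v-cover. Let $\mathcal N$ be the sheaf of $K^p/K_1^p$-invariants in $u_*(N/\ell^n)$. Its formation commutes with base change, and on the Shimura variety the same formula defines $\calL_n$. Hence $\mathcal N$ pulls back to $\calL_n$, compatibly with $G(\bbQ_p)$ and $\varphi$. We work over $\bar\bbF_p$ and put $\calF=R\bar\pi_*\mathcal N$.

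The part of the Hecke correspondence for $V$ which lies over the trivial stratum is
\[
\Bun_G\xleftarrow{\ b\ }\mathcal Y=[\Gr_{\mu^{-1}}/(G(\bbQ_p)\times\varphi^{\bbZ})]\xrightarrow{\ q\ }[*/G(\bbQ_p)]\times\mathrm{Div}^1 .
\]
Since $\mu$ is minuscule, $b$ is cohomologically smooth and $i_1^*T_V=Rq_*b^*[d](d/2)$. By Theorem \ref{thm:igusa}, the pullback of $\bar\pi$ along $b$ is the map $[\Sh_{K^p}^\diamondsuit/(G(\bbQ_p)\times\varphi^\bbZ)]\to\mathcal Y$. Smooth base change \cite[\S23]{Sch} shows that $b^*\calF$ is the direct image of $\calL_n$ under this map. The cohomology groups of $Rq_*b^*\calF$, as smooth representations with $W$-action, are therefore the colimits over $K_p$ of the cohomology groups of $\calL_n$ on the analytifications of the $\Sh_{K^pK_p}$. By Huber's comparison theorem these are the algebraic cohomology groups.
\end{proof}

\subsection{Matrix-valued excursion operators}
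Fix $i$, and put $\bfH(U)=H^{i-d}(i_1^*T_U\calF)$. For each $I$, this is an $\calO$-linear functor from $\mathrm{Rep}(\hG^I)$ to $\Lambda[W^I]$-modules. Functoriality in $I$ gives the \emph{fusion} rule: restricting $U$ along the homomorphism $\hG^J\to\hG^I$ attached to a map $I\to J$ leaves the module $\bfH(U)$ unchanged, and restricts the action along $W^J\to W^I$. In particular, $\bfH$ can be applied to any map which is equivariant for the diagonal copy of $\hG$.

Let $\hG^2$ act on $\calO[\hG]$ by $((g_1,g_2)u)(x)=u(g_2^{-1}xg_1)$. Then $\calO[\hG]$ is a filtered union of objects $U$ of $\mathrm{Rep}(\hG^2)$, and the functional $\epsilon(u)=u(1)$ is invariant under the diagonal. A conjugation-invariant function $h\in U$ is also invariant under the diagonal. It thus defines an endomorphism
\[
e_h:\ \mathrm{id}\xrightarrow{\ h\ }T_U\xrightarrow{(\gamma,1)}T_U\xrightarrow{\ \epsilon\ }\mathrm{id}
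\]
of the identity functor of $\calD$. This is an excursion operator in the sense of \cite[\S VIII.4]{FS}. Through the fully faithful functor $i_{1!}$, it gives an element of the Bernstein centre of $G(\bbQ_p)$ over $\Lambda$.

The construction of \cite{FS} also works with coefficients in $\calO$ and in $\Ql$, compatibly with change of coefficients. So these elements are the reductions of a single element $z_h$ of the Bernstein centre over $\calO$. On the invariants of an open pro-$p$ subgroup, $z_h$ acts by a Hecke operator with coefficients in $\calO$. By the definition of Fargues--Scholze parameters, $z_h$ acts on an irreducible $\Ql$-representation with parameter $\phi$ by the scalar $h(\phi(\gamma))$. These parameters are compatible with class field theory and with parabolic induction \cite[Theorem I.9.6]{FS}. Hence, after replacing $s$ by $s^{-1}$ if necessary,
\begin{equation}\label{eq:satake}
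z_h\text{ acts on }\pi_p\text{ by the scalar }h(s).
\end{equation}

Now let
\[
A=(\calO[\hG]\otimes\End(V))^{\hG}
\]
be the algebra of regular maps $f:\hG\to\End(V)$ such that $f(gxg^{-1})=r(g)f(x)r(g)^{-1}$. It contains $r$ itself. It also contains the invariant functions $h$, viewed as scalar matrices.

\begin{proposition}\label{prop:action}
There is a homomorphism of $\calO$-algebras $S:A\to\End_\Lambda(\bfH(V))$ such that $S(r)=\gamma$, and $S(h)=z_h$ for every invariant function $h$.
\end{proposition}

\begin{proof}
Given $f\in A$, choose $U\subset\calO[\hG]$ as above with $f\in U\otimes\End(V)$. We make $U\otimes V$ a representation of $\hG^2$ by letting the second factor act on $V$. The map $\alpha_f:V\to U\otimes V$ which sends $w$ to the function $x\mapsto f(x)w$ is equivariant for the diagonal. Define
\[
S(f)=\bfH(\epsilon\otimes1)\circ(\gamma,1)\circ\bfH(\alpha_f).
\]
This does not change when $U$ is enlarged, so it is well defined and linear in $f$.

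Let $U'$ be any object of $\mathrm{Rep}(\hG^2)$, and let $\alpha:V\to U'$ and $\beta:U'\to V$ be equivariant for the diagonal. We claim that
\begin{equation}\label{eq:coefficient}
\bfH(\beta)\circ(\gamma,1)\circ\bfH(\alpha)=S(f),\qquad\text{where }f(x)=\beta\circ(x,1)\circ\alpha .
\end{equation}
Indeed, for $U$ large, sending $u'$ to the function $x\mapsto\beta((x,1)u')$ defines a $\hG^2$-equivariant map $\delta:U'\to U\otimes V$. It satisfies $\delta\alpha=\alpha_f$ and $(\epsilon\otimes1)\delta=\beta$. As $\bfH(\delta)$ commutes with $(\gamma,1)$, the claim follows. Taking $\alpha$ and $\beta$ to be the identity, with $U'=V\boxtimes1$ and then $U'=1\boxtimes V$, we find $S(r)=\gamma$ and $S(1)=1$.

Next take $f_1,f_2\in A$, with corresponding $U_1,U_2$. Let $(g_1,g_2,g_3)\in\hG^3$ act on $U_2\otimes U_1\otimes V$ through $(g_j,g_3)$ on $U_j$ and through $g_3$ on $V$. As maps $U_2\otimes V\to U_1\otimes V$, we have
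\[
\alpha_{f_1}\circ(\epsilon\otimes1)=(\epsilon\otimes1\otimes1)\circ(1\otimes\alpha_{f_1}).
\]
The map $1\otimes\alpha_{f_1}$ is $\hG^2$-equivariant if we restrict along $(g,g')\mapsto(g',g,g')$. The map $\epsilon\otimes1\otimes1$ is $\hG^2$-equivariant if we restrict along $(g,g')\mapsto(g,g',g')$. By fusion,
\[
S(f_1)S(f_2)=\bfH(\epsilon\otimes\epsilon\otimes1)\circ(\gamma,1,1)(1,\gamma,1)\circ\bfH\big((1\otimes\alpha_{f_1})\alpha_{f_2}\big).
\]
Now restrict along $(g,g')\mapsto(g,g,g')$ and apply \eqref{eq:coefficient}. The function which appears is $x\mapsto f_1(x)f_2(x)$, so $S(f_1)S(f_2)=S(f_1f_2)$.

Finally, let $h$ be an invariant function. Since $T_{U\otimes V}=T_UT_V$, the operator $S(h)$ is induced by the value of $e_h$ on the object $T_V\calF$. The transformation $e_h$ commutes with shifts, with the map $i_{1!}i_1^*T_V\calF\to T_V\calF$, and with the images under $i_{1!}$ of the truncation maps of $i_1^*T_V\calF$. It therefore acts on each cohomology group of $i_1^*T_V\calF$ by $z_h$.
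\end{proof}

\subsection{Strongly regular conjugacy classes}

\begin{lemma}\label{lem:minpoly}
Let $s\in\hG(\Ql)$ be semisimple and strongly regular, and let $P$ be the minimal polynomial of $r(s)$. There are elements $a_j\in A\otimes\Ql$, and invariant functions $h_j\in\Ql[\hG]$ with $h_j(s)=0$, such that $P(r)=\sum_ja_jh_j$.
\end{lemma}

\begin{proof}
We work over $\Ql$. Put $R=r(\hG)$ and $t=r(s)$. The adjoint group of $R$ is $\hG_\mu$, so the centralizer of $t$ in $R$ is a maximal torus $T$. Let $\Omega$ be its Weyl group, and consider the Chevalley map $c:R\to R/\!/R=T/\Omega$.

The stabilizer of $t$ in $\Omega$ is trivial, so $c|_T$ is \'etale at $t$. Hence $c$ is smooth at $t$, and thus at every conjugate of $t$. If $c(x)=c(t)$, then the semisimple part of $x$ is conjugate to $t$. The unipotent part of $x$ then lies in a torus, and is trivial. So the scheme-theoretic fibre of $c$ through $t$ is the conjugacy class of $t$ with its reduced structure. In other words, the ideal of this class in $\Ql[R]$ is generated by invariant functions $h_j$ vanishing at $t$.

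The $\End(V)$-valued function $x\mapsto P(x)$ on $R$ vanishes on the class of $t$. It therefore equals $\sum_ja_jh_j$ with $a_j\in\Ql[R]\otimes\End(V)$. This function and the $h_j$ are $R$-invariant, so we may replace each $a_j$ by its projection to the $R$-invariants. We conclude by pulling back to $\hG$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ES}}
Enlarge $\calO$ and clear denominators in Lemma \ref{lem:minpoly}. We obtain a non-zero constant multiple $P_0\in\calO[T]$ of $P$ and an identity $P_0(r)=\sum_ja_jh_j$ in $A$, with $h_j(s)=0$. It does not depend on $n$. By Propositions \ref{prop:sheaf} and \ref{prop:action},
\begin{equation}\label{eq:ES}
P_0(\lambda\gamma)=\sum_jS(a_j)\,z_{h_j}\qquad\text{on }\varinjlim_{K_p}H^i(\Sh_{K^pK_p,\bar E},\calL_n),
\end{equation}
where the scalar $\lambda=p^{\pm d/2}$ accounts for the Tate twist.

Let $K=K^pK_p$ with $K_p$ a pro-$p$ group. Then $H^i(\Sh_{K,\bar E},\calL_n)$ injects into the colimit, because the transition maps have degree prime to $\ell$. Let $x\in H^i(\Sh_{K,\bar E},\calL)$ be killed by all the $z_{h_j}$. By \eqref{eq:ES}, the class $P_0(\lambda\gamma)x$ maps to zero in $H^i(\Sh_{K,\bar E},\calL_n)$ for every $n$. Hence it is zero. As $\Ql$ is flat over $\calO$, such classes $x$ span the common kernel of the $z_{h_j}$ on $H^i(\Sh_{K,\bar E},\calL_\xi)$. By \eqref{eq:satake}, this kernel contains the $K$-invariants of the sum of all the copies of $\pi_p$.

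Letting $K$ shrink, we see that this sum is killed by $P(\lambda\gamma)$. The roots of $P$ are simple, and they are the eigenvalues of $r(s)$. This gives both assertions. \qed

\subsection{Passage to intersection cohomology}

\begin{corollary}\label{cor:IH}
Suppose that $\pi^\infty$ is non-residual, that $\pi_p$ and $\sigma_{\pi^\infty}$ are unramified at $v$, and that $s_v$ is strongly regular. Then $\sigma_{\pi^\infty}(\Frob_v)$ is semisimple, and the ratio of any two of its eigenvalues is a ratio of two eigenvalues of $r_{-\mu}(s_v)$.
\end{corollary}

\begin{proof}
The restriction map from the intersection cohomology of $\Sh_K^{\min}$ to the cohomology of $\Sh_K$ is equivariant for the Galois and Hecke actions. Under Zucker's isomorphism it is the natural map from $L^2$-cohomology to cohomology, and this is injective on the cuspidal part \cite[\S5]{Bor}. By hypothesis, $V^i(\pi^\infty)\otimes\pi^\infty$ lies in the cuspidal part. It is a sum of copies of $\pi_p$, so Theorem \ref{thm:ES} applies to it.
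\end{proof}

\section{Semisimplicity criterion}

\subsection{An abstract criterion}
In this subsection $\Gamma$ is a profinite group, and representations are continuous and finite-dimensional over $\Ql$. Recall that $\rho$ is semisimple if and only if $M_\rho$ is reductive, and that $M_\rho$ does not change on passing to an open subgroup. Recall also that a surjection of connected reductive groups maps the centre onto the centre.

\begin{proposition}\label{prop:criterion}
Let $\rho:\Gamma\to\GL(Y)$ be such that $\rho(g)$ is semisimple for $g$ in a dense subset of an open subgroup. If the centre of $M_{\rho^{\sss}}$ consists of scalars, then $\rho$ is semisimple.
\end{proposition}

\begin{proof}
Write $M=M_\rho=R\ltimes U$, with $U$ the unipotent radical and $R$ a Levi subgroup. Let $T$ be a maximal torus of $R$, hence of $M$, and let $C$ be its centralizer in $M$. The semisimple elements are Zariski dense in $M$, and each of them is conjugate into $T$. So the conjugation map $M/C\times T\to M$ is dominant, and $\dim C=\dim T$. Since $\Lie(C)=\Lie(M)^T$, we get $\Lie(U)^T=0$.

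The group $R$ is reductive, so $Y$ and $Y^{\sss}$ are isomorphic as representations of $R$. Moreover $R$ surjects onto $M_{\rho^{\sss}}$. Hence the centre of $R$ acts on $Y$ by scalars, and it acts trivially on $\Lie(U)\subset\End(Y)$. Every irreducible $R$-constituent of $\Lie(U)$ thus has its highest weight in the root lattice, and so has a non-zero $T$-fixed vector. It follows that $\Lie(U)=0$.
\end{proof}

\begin{proposition}\label{prop:centre}
Let $\rho$ and $\theta$ be semisimple representations of $\Gamma$, and let $m\geq1$. Suppose that, for $g$ in a dense subset of an open subgroup, every ratio of two eigenvalues of $\rho(g)$ is an eigenvalue of $\theta(g)^{\otimes m}$. If $M_\theta$ has trivial centre, then the centre of $M_\rho$ consists of scalars.
\end{proposition}

\begin{proof}
The group $J=M_{\theta\oplus\rho}\subset M_\theta\times M_\rho$ is reductive and surjects onto both factors. Let $Q_x$ denote the characteristic polynomial of $x^{\otimes m}$. The condition that $Q_x(y\otimes y^{-1})$ be nilpotent is closed in $(x,y)$. It holds on a Zariski dense subset of $J$, hence on all of $J$.

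Let $y$ be central in $M_\rho$, and lift it to a central element $(x,y)$ of $J$. Then $x$ is central in $M_\theta$, so $x=1$. Therefore all the eigenvalues of $y$ are equal. As $y$ is semisimple, it is a scalar.
\end{proof}

\subsection{Two consequences of the existence of $\theta$}
Let $\theta$ be an adjoint Galois representation for $\pi^\infty$. Its restriction to any finite extension of $E'$ is again one.

\begin{lemma}\label{lem:regular}
After replacing $E'$ by a finite extension, $s_v$ is strongly regular for $v$ in a set of density one.
\end{lemma}

\begin{proof}
Enlarge $E'$ so that $\theta(\Gamma_{E'})$ lies in $M_\theta$ and acts trivially modulo $\ell^2$ on some lattice. Let $D\subset M_\theta$ be the set of elements whose characteristic polynomial vanishes at $1$ to order greater than the rank of $\hg_\mu$. It is closed and stable under conjugation, and it is a proper subset by (b). Every non-empty open subset of the compact $\ell$-adic Lie group $\theta(\Gamma_{E'})$ is Zariski dense in $M_\theta$. So $D$ meets this Lie group in an analytic subset with empty interior, which has Haar measure zero. By the Chebotarev density theorem \cite[I.2.2]{Ser}, there is a set of places $v$ of density one for which (a) holds and $\theta(\Frob_v)\notin D$.

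For such a $v$, let $t$ be the image of $s_v$ in $\hG_\mu$, and let $T$ be a maximal torus containing $t$. By (a), the centralizer of $t$ has dimension at most $\dim T$. It remains to see that it is connected. The values of the roots at $t$ are eigenvalues of $\theta(\Frob_v)$, so they lie in the torsion-free group $1+\ell^2\overline{\bbZ}_\ell$. The roots generate $X^*(T)$ because $\hG_\mu$ is adjoint. Hence the closed subgroup generated by $t$ has torsion-free character group, and is a torus. The centralizer of a torus is connected.
\end{proof}

\begin{lemma}\label{lem:nonresidual}
If $M_\theta$ is a semisimple group, then $\pi^\infty$ is non-residual.
\end{lemma}

\begin{proof}
Suppose that $\pi=\pi_\infty\otimes\pi^\infty$ is residual and $\xi$-cohomological. Then $\pi$ is a subquotient of the normalized induction of a cuspidal representation $\tau$ of a proper Levi subgroup $L$ of $G$. Let $A_L$ be the maximal $\bbQ$-split torus in $Z_L\cap G^{\der}$, and let $\omega$ be the central character of $\tau$. By Langlands's criterion for square integrability \cite[I.4.11]{MW}, $\omega$ is not unitary on $A_L(\bbA)$. We can therefore choose a cocharacter $a$ of $A_L$, lying in the coroot lattice of $G$, such that
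\[
\omega\circ a=\eta\,|\cdot|^z,\qquad\eta\text{ of finite order},\quad\mathrm{Re}(z)\neq0 .
\]
The number $z$ is the pairing of $a$ with a representative of the infinitesimal character of $\pi_\infty$. This is the infinitesimal character of an algebraic representation, so $z\in\bbZ$.

View $a$ as an element of the root lattice of $\hG$. Being defined over $\bbR$, the cocharacter $a$ is trivial in the compact factors of $G^{\ad}_\bbR$. So it lies in the root lattice of $\hG_\mu$, and it is a weight of $\hg_\mu^{\otimes m}$ for some $m$. For almost all $v$ of degree one, $s_v$ is represented by the Satake parameter of $\tau_p$, on which $a$ takes the value $\eta_p(p)p^{-z}$. Enlarge $E'$ so that it contains the field cut out by $\eta$. Then $p^{-z}$ is an eigenvalue of $\theta(\Frob_v)^{\otimes m}$ for $v$ in a set of density one.

Let $\chi$ be the power of the cyclotomic character with $\chi(\Frob_v)=p^{-z}$. By Chebotarev's theorem, $y$ is an eigenvalue of $x^{\otimes m}$ for all $(x,y)\in M_{\theta\oplus\chi}$. This group surjects onto the semisimple group $M_\theta$, and onto $\bbG_m$ because $z\neq0$. It therefore equals $M_\theta\times\bbG_m$. Taking $x=1$ and $y\neq1$ gives a contradiction.
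\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Part (1) follows from Lemma \ref{lem:regular} and Corollary \ref{cor:IH}. For (2), we pass to the Galois group of the maximal extension unramified outside a suitable finite set. By (1) and Chebotarev's theorem, $\sigma_{\pi^\infty}(g)$ is semisimple for $g$ in a dense subset of an open subgroup. The same then holds for the subquotient $\rho$, and Proposition \ref{prop:criterion} applies. If $\rho^{\sss}$ is a multiple of a strongly irreducible representation, the condition on the centre holds by Schur's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $M_\theta$ is reductive with trivial centre, so it is semisimple. By Lemma \ref{lem:nonresidual}, $\pi^\infty$ is non-residual.

The difference of two weights of $V_{-\mu}$ lies in the root lattice of $\hG_\mu$. Choose $m$ such that all these differences are weights of $\hg_\mu^{\otimes m}$. (If $\hg_\mu=0$, then $d=0$ and $\Gamma_E$ acts through characters, so we may exclude this case.) By Lemma \ref{lem:regular}, Corollary \ref{cor:IH} and (a), after enlarging $E'$, every ratio of two eigenvalues of $\sigma_{\pi^\infty}(\Frob_v)$ is an eigenvalue of $\theta(\Frob_v)^{\otimes m}$ for $v$ in a set of density one. Chebotarev's theorem and Proposition \ref{prop:centre} show that the centre of the connected monodromy group of $\sigma_{\pi^\infty}^{\sss}$ consists of scalars. Now apply Theorem \ref{thm:general}(2) with $\rho=\sigma_{\pi^\infty}$.
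\end{proof}

\begin{remark}\label{rem:sharp}
The condition on the centre is optimal for an argument of this kind. Suppose that $\theta=\Ad\circ\phi_\pi$ and that $M_\theta$ has non-trivial centre. Then some central element of $R=M_{r_{-\mu}\circ\phi_\pi}$ is not a scalar. Write $V_{-\mu}=Y_1\oplus Y_2$, where $Y_1$ is one of its eigenspaces and $Y_2$ is the sum of the others. The group $R\ltimes\Hom(Y_2,Y_1)$ acts non-semisimply on $V_{-\mu}$. Yet $Y_1$ and $Y_2$ have no weight in common, so a general element of this group is conjugate to its image in $R$.
\end{remark}

\section{Applications to some Shimura varieties}

We use two lemmas to verify Definition \ref{def:adjoint}. Conditions (a) and (b) make sense for any ideal of $\hg_\mu$ in place of $\hg_\mu$.

\begin{lemma}\label{lem:sen}
Suppose that $\theta$ is Hodge--Tate at some place above $\ell$ and that, for some embedding, the Hodge--Tate weight $0$ has multiplicity at most the rank. Then \textup{(b)} holds.
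\end{lemma}

\begin{proof}
By \cite{Sen}, $M_\theta$ has a cocharacter whose weights are these Hodge--Tate weights. Evaluate it at an element of infinite order.
\end{proof}

\begin{lemma}\label{lem:product}
Let $\hg_\mu=\bigoplus_j\hg_j$ be a decomposition into ideals. Let $\theta_j$ be a semisimple, almost everywhere unramified representation satisfying \textup{(a)} and \textup{(b)} for $\hg_j$. Then $\theta=\bigoplus_j\theta_j$ is an adjoint Galois representation. If every $M_{\theta_j}$ has trivial centre, then so does $M_\theta$.
\end{lemma}

\begin{proof}
The group $M_\theta\subset\prod_jM_{\theta_j}$ surjects onto each factor, which gives the last assertion. For each $j$, the elements of $M_\theta$ whose $j$-th component satisfies the bound in (b) form a non-empty open subset. These subsets have a common point because $M_\theta$ is irreducible.
\end{proof}

\subsection{Proof of Corollary \ref{cor:lee}}
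Let $\theta$ be the action of $\phi_\pi$ on $\hg_\mu$. It satisfies (a), and it satisfies (b) by Lemma \ref{lem:sen}. In case (2), the centre of $M_{\phi_\pi}$ is central in $\hG$. It surjects onto the centre of $M_\theta$, which is therefore trivial.

In case (1), we have $\hg_\mu=\bigoplus_\tau\hg_\tau$ and $\theta=\bigoplus_\tau\theta_\tau$, where $\theta_\tau$ is the action by conjugation of $\rho_{\pi,\mu_\tau}$ on $\hg_\tau\subset\End(V_{-\mu_\tau})$. By (L1) and Schur's lemma, the centre of $M_{\rho_{\pi,\mu_\tau}}$ consists of scalars. So each $M_{\theta_\tau}$ has trivial centre, and hence so does $M_\theta$.

Finally, suppose that (L2) is assumed in place of the regularity of the cocharacter. By \cite{Sen}, $M_{\rho_{\pi,\mu_\tau}}$ contains an element with distinct eigenvalues. Its centralizer in $\hg_\tau$ consists of commuting semisimple elements, so its dimension is at most the rank of $\hg_\tau$. Thus (b) holds by Lemma \ref{lem:product}. In every case Theorem \ref{thm:main} applies. \qed

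\subsection{Proof of Theorem \ref{thm:steinberg}}\label{ss:steinberg}
We start with a general reduction. Suppose that $G^{\ad}=\Res_{F/\bbQ}H^{\ad}$ with $H^{\ad}$ absolutely simple, and let $\widehat{\mathfrak h}$ be the Lie algebra of the dual group of $H^{\ad}$. Then $\hg_\mu$ is a sum of copies of $\widehat{\mathfrak h}$, indexed by the non-compact places $\tau:F\to\bbR$. Take $E'$ Galois over $\bbQ$ and large. The $\tau$-component of $s_v$ is the Satake parameter at the place $\tau^{-1}(v)$ of $F$. So a representation $\theta_0$ of an open subgroup of $\Gamma_F$ which satisfies (a) and (b) for $\widehat{\mathfrak h}$ gives, by transport along each $\tau$, representations $\theta_\tau$ as in Lemma \ref{lem:product}, with $M_{\theta_\tau}\simeq M_{\theta_0}$. It is thus enough to find $\theta_0$ and to compute the centre of $M_{\theta_0}$.

Let $\pi^*$ be as in the theorem, twisted so as to be $L$-algebraic. Kret and Shin \cite[Theorem A]{KS1}, \cite[Theorem A]{KS2} construct a semisimple representation $\Gamma_F\to{}^LG^*$ which matches the Satake parameters of $\pi^*$ at almost all places. They also show that its connected monodromy group in the adjoint group of $\widehat{G^*}$ is one of the following:
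\begin{description}
\item[symplectic] $\SO_{2g+1}$, a principal $\PGL_2$, or (if $g=3$) $G_2$;
\item[orthogonal] $\mathrm{PSO}_{2n}$, $\SO_{2n-1}$, a principal $\PGL_2$, or (if $n=4$) $G_2$ or $\SO_7$ in its projective spin representation.
\end{description}
Let $\theta_0$ be the resulting action on $\widehat{\mathfrak h}$. Each group in the list contains a principal $\PGL_2$, hence a regular semisimple element, so (b) holds. Each of them has trivial centre. We conclude by Theorem \ref{thm:main}. \qed

\subsection{Classical groups}
Suppose now that $G^{\der}\subset\Res_{F/\bbQ}H_0\subset G$. Here $H_0$ is a classical group in the sense of \cite{Shi}, not necessarily quasi-split, over a totally real field $F$, with absolutely simple adjoint group. It is symplectic, special orthogonal, or unitary for a CM extension $\tilde F/F$. In the first two cases put $\tilde F=F$. If $H_0$ is an even orthogonal group, we assume that the infinitesimal character of $\xi$ remains regular in the standard representation of $\widehat{H}_0$. For the other groups this is automatic.

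Let $\pi$ be cuspidal and $\xi$-cohomological. Restricting cusp forms gives a cuspidal representation of $H_0(\bbA_F)$, whose Satake parameters and infinitesimal character are induced by those of $\pi$. By \cite[\S\S1.1--1.2]{Shi}, it has a weak transfer $\Pi$ to $\GL_N(\bbA_{\tilde F})$, compatible with almost all Satake parameters and with infinitesimal characters. This transfer is an isobaric sum of (conjugate) self-dual discrete representations. Applying \cite[Theorem 2.1.1]{BLGGT} to the cuspidal support of $\Pi$, we get a semisimple representation
\[
R_\pi:\Gamma_{\tilde F}\longrightarrow\GL_N(\Ql)
\]
with distinct Hodge--Tate weights. At almost every place, its Frobenius eigenvalues are the Satake eigenvalues of $\Pi$ multiplied by a fixed half-integral power of the norm.

\begin{theorem}\label{thm:classical}
In the above setting, the following statements hold for every $\ell$.
\begin{enumerate}
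\item $\pi^\infty$ has an adjoint Galois representation.
\item If $R_\pi$ is strongly irreducible, then $\sigma_{\pi^\infty}$ is semisimple. If $H_0$ is symplectic, it suffices that $R_\pi$ be irreducible.
\item Suppose that $\Sh_K$ is projective or that $\xi$ has regular highest weight. Then there is a finite extension $E''/E$ such that $\Frob_v$ is semisimple on the whole of $IH^*(\Sh^{\min}_{K,\bar E},\calL_\xi)$, for $v$ in a set of places of $E''$ of density one.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the reduction in \S\ref{ss:steinberg}. In the unitary case, let $\theta_0$ be the trace zero part of $R_\pi\otimes R_\pi^\vee$. In the other cases $R_\pi\simeq R_\pi^\vee\otimes\chi$ for a power $\chi$ of the cyclotomic character. We then let $\theta_0$ be $\wedge^2R_\pi\otimes\chi^{-1}$ if $\widehat H_0$ is orthogonal, and $\mathrm{Sym}^2R_\pi\otimes\chi^{-1}$ if $\widehat H_0$ is symplectic. Condition (a) is clear. As the weights of $R_\pi$ are distinct, the Hodge--Tate weight $0$ of $\theta_0$ has multiplicity $N-1$ in the unitary case and $\lfloor N/2\rfloor$ otherwise. This is the rank of $\widehat{\mathfrak h}$, so Lemma \ref{lem:sen} proves (1).

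In every case $\theta_0$ is a summand of $R_\pi\otimes R_\pi^\vee$. If $R_\pi$ is strongly irreducible, the centre of $M_{R_\pi}$ consists of scalars. Then $M_{\theta_0}$ has trivial centre, and Theorem \ref{thm:main} applies.

Suppose that $H_0$ is symplectic and $R_\pi$ is irreducible. Then $N$ is odd, and after a Tate twist $R_\pi$ is self-dual. The weights of a maximal torus of $M_{R_\pi}$ are distinct by \cite{Sen}, and they are stable under negation. So the zero weight occurs exactly once. Consequently exactly one irreducible $M_{R_\pi}$-summand of $R_\pi$ has a zero weight. This summand is stable under the normalizer of $M_{R_\pi}$, hence under $\Gamma_F$. Thus $R_\pi$ is strongly irreducible, which completes the proof of (2).

In (3), only finitely many $\pi^\infty$ contribute at level $K$, and all of them are non-residual. Apply (1) and Theorem \ref{thm:general}(1) to each, and take the compositum of the resulting fields.
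\end{proof}

\begin{remark}
If $\Pi$ is cuspidal, then $R_\pi$ is expected to be irreducible for every $\ell$, and this is known for a set of primes $\ell$ of positive density \cite{PT}. For symplectic groups and cuspidal $\Pi$, Theorem \ref{thm:classical}(2) reduces semisimplicity to this conjecture, in all weights.
\end{remark}

\begin{remark}
Through \cite{KS1,KS2,Shi}, Theorems \ref{thm:steinberg} and \ref{thm:classical} depend on the stabilization of the twisted trace formula, and so on the weighted fundamental lemmas, for which see \cite{HD}. Theorems \ref{thm:main}, \ref{thm:general} and \ref{thm:ES} and Corollary \ref{cor:lee} make no use of these results.
\end{remark}

\end{document}
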